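\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Minimal models of distributions in the case $\nu=0$]{Minimal models for foliations and distributions of numerical log Kodaira dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cl}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notanddef}[thm]{Notation and Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

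\begin{abstract}
Log canonical foliated pairs of numerical log Kodaira dimension $0$ have log minimal models, in every dimension and every rank. The proof does not use integrability, so it applies to all distributions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this article are normal and projective over $\mathbb C$, and our terminology for pairs is that of \cite{KM}. A \emph{distribution} on $X$ is a saturated subsheaf $\F\subseteq T_X$. It is a \emph{foliation} if it is closed under the Lie bracket. The minimal model conjecture is expected to extend to foliations in the following form.

\begin{conj}[Minimal model conjecture for foliations]\label{conj}
Let $(X,\F,\Delta)$ be a log canonical foliated pair. If $K_\F+\Delta$ is pseudo-effective, then $(X,\F,\Delta)$ has a log minimal model.
\end{conj}

For $\F=T_X$ this is the usual conjecture. In that case Gongyo \cite{G} proved it for $\Q$-factorial dlt pairs with $\nu(K_X+\Delta)=0$, extending Druel's theorem for klt pairs \cite{D}. The theory of ordinary pairs has since gone much further. Matsumura and Zhong treat compact K\"ahler klt pairs with $\nu=0$ \cite{MZ}, and the preprints \cite{O1,O2} announce minimal models and abundance for all projective lc pairs with rational boundary.

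For $\F\ne T_X$, the earlier results known to us restrict the dimension, the rank or the leaves. Minimal models have been constructed on surfaces \cite{Br,M1}, on threefolds \cite{CS1,CS2,SS1}, and for foliations by curves on stacks \cite{M2}. In arbitrary dimension and rank, the program has been developed for \emph{algebraically integrable} foliations in \cite{ACSS,CHLX,LMX,C+}; the case $\nu=0$ is treated in \cite{CHLX}. We extend Gongyo's theorem with none of these restrictions.

\begin{thm}\label{main1}
Let $X$ be a normal projective variety, $\F$ a distribution on $X$, and $\Delta$ an effective $\R$-divisor. Suppose that $(X,\F,\Delta)$ is log canonical and that $\nu(K_\F+\Delta)=0$. Then $(X,\F,\Delta)$ has a log minimal model $(Y,\F_Y,\Delta_Y)$, where $Y$ is $\Q$-factorial and klt and $K_{\F_Y}+\Delta_Y\equiv0$.

If $X$ is $\Q$-factorial and klt, then a $(K_\F+\Delta)$-minimal model program with scaling of an ample divisor can be run, and every such program ends with a model of this kind.
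\end{thm}

The case $\F=T_X$ contains the existence theorem of \cite{G}. The argument of Druel and Gongyo rests on \cite{BCHM}, so our task is to provide the results of \cite{BCHM} for distributions. In particular we obtain the following.

\begin{thm}\label{main2}
Let $(X,\F,\Delta)$ be log canonical, with $X$ $\Q$-factorial and klt, and let $A$ be an ample $\R$-divisor. Then some $(K_\F+\Delta+A)$-minimal model program ends either with a Mori fiber space or with a model on which the transform of $K_\F+\Delta+A$ is semi-ample.
\end{thm}

The difficulty is that a $K_\F$-negative ray can be $K_X$-positive. When the leaves are algebraic, their fibration supplies a boundary $B$ that makes the ray $(K_X+B)$-negative. In general there may be no invariant divisor at all. We obtain $B$ from the next estimate, in which $l_X$ and $l_\F$ are log discrepancies and $\sigma_E$ is Nakayama's asymptotic multiplicity.

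\begin{thm}\label{main3}
Let $(X,B)$ be a $\Q$-factorial klt pair with $K_X+B$ nef, and let $\F$ be any distribution on $X$. Then $K_\F+B$ is pseudo-effective, and
$$\sigma_E(K_\F+B)\le l_X(E)-l_\F(E)$$
for every prime divisor $E$ over $X$.
\end{thm}

The pseudo-effectivity is essentially due to Campana and P\u aun \cite{CP}; the point is the bound on $\sigma_E$. It plays the role that nefness of the moduli part \cite{ACSS} plays for fibrations. To prove it we apply the Bochner formula to solutions of Monge--Amp\`ere equations, as Enoki \cite{E} and Guenancia \cite{Gu} do. We then compare with an auxiliary equation, a device taken from \cite{GPSS}. We also use the divisors $tK_\F+(1-t)K_X$, which come from the theory of adjoint foliated structures \cite{SS2,C+}.

Section \ref{sec2} collects the known results that we need, and Section \ref{sec3} constructs approximations of big divisors. Theorem \ref{main3} is proved in Section \ref{sec4}, Theorem \ref{main2} in Section \ref{sec5}, and Theorem \ref{main1} in Section \ref{sec6}.

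\begin{notanddef}
A distribution $\F$ on $X$ induces a distribution $\F_W$ on each birational model $W$. Its canonical divisor is given by $\mathcal O_X(-K_\F)\simeq\det\F$, and canonical divisors are chosen compatibly on all models. For a prime divisor $E$ on $W$, put $\iota(E)=0$ if $\F_W$ is tangent to $E$ at its general point, and $\iota(E)=1$ otherwise.

Let $\Delta\ge0$ be such that $K_\F+\Delta$ is $\R$-Cartier. For a birational morphism $\pi:W\to X$ and a prime divisor $E\subset W$, put
$$l_{\F,\Delta}(E)=\ord_E\bigl(K_{\F_W}-\pi^*(K_\F+\Delta)\bigr)+\iota(E).$$
We write $l_\F=l_{\F,0}$ and $l_X=l_{T_X}$. We call $(X,\F,\Delta)$ \emph{log canonical} (\emph{lc}) if $l_{\F,\Delta}(E)\ge0$ for all $E$.

Let $\phi:X\dashrightarrow Y$ be birational, and put $\Delta_Y=\phi_*\Delta+\sum\iota(E)E$, where $E$ runs over the $\phi^{-1}$-exceptional prime divisors. We call $(Y,\F_Y,\Delta_Y)$ a \emph{log minimal model} if it is $\Q$-factorial and lc, $K_{\F_Y}+\Delta_Y$ is nef, and $l_{\F,\Delta}\le l_{\F_Y,\Delta_Y}$, with strict inequality at the $\phi$-exceptional prime divisors of $X$.
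\end{notanddef}

\section{Preliminaries}\label{sec2}

For a pseudo-effective $\R$-Cartier divisor $D$ on $X$ and a prime divisor $E$ over $X$, let $\sigma_E(D)$ be the coefficient of $E$ in the negative part of the divisorial Zariski decomposition of $\pi^*D$. Here $\pi:W\to X$ is any resolution containing $E$. If $D$ is a big $\Q$-divisor, then $\sigma_E(D)=\inf_m\frac1m\ord_E|mD|$. As in \cite{G}, $\nu$ denotes Nakayama's numerical dimension $\kappa_\sigma$.

\begin{lem}[{\cite[III.1, III.5, V.2.7]{N}}]\label{sigma}
The following hold.
\begin{itemize}
\item[(1)] The function $\sigma_E$ is homogeneous, subadditive and lower semicontinuous on the pseudo-effective cone. It vanishes on nef classes, and $\sigma_E(D)\le\ord_ED$ if $D\ge0$.
\item[(2)] Let $\pi:W\to X$ be birational and $G\ge0$ a $\pi$-exceptional $\R$-Cartier divisor. Then $\pi^*D+G$ is pseudo-effective if and only if $D$ is. In that case $\sigma_E(\pi^*D+G)=\sigma_E(D)+\ord_EG$ and $\nu(\pi^*D+G)=\nu(D)$.
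\item[(3)] If $X$ is $\Q$-factorial and $\nu(D)=0$, then $D\equiv\sum_{E\subset X}\sigma_E(D)E$, and the sum is finite.
\end{itemize}
\end{lem}

\begin{lem}\label{compare}
Let $X$ be $\Q$-factorial and klt. If $G$ is an $\R$-Cartier divisor on a birational model of $X$, then there is a constant $C$ with $|\ord_EG|\le C\,l_X(E)$ for all $E$. If $X'$ is a $\Q$-factorial klt birational model of $X$, then $l_{X'}\le C'\,l_X$ for some constant $C'$.
\end{lem}

\begin{proof}
On a common resolution, both $G$ and $-G$ are bounded above by the pull-back of an effective Cartier divisor $G_0$ on $X$. The pair $(X,\epsilon G_0)$ is lc for small $\epsilon>0$, which gives the first assertion. For the second, take $G$ to be the difference of the pull-backs of $K_X$ and $K_{X'}$.
\end{proof}

\begin{thm}[{\cite[Corollaries 1.4.1, 1.4.2, 3.9.2]{BCHM}}]\label{bchm}
Let $(X,B+C)$ be a $\Q$-factorial klt pair with $B,C\ge0$. Suppose that $B$ is big and $K_X+B+C$ is nef. Then $K_X+B+C$ is semi-ample. Moreover, a $(K_X+B)$-minimal model program with scaling of $C$ can be run, and every such program terminates.
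\end{thm}

We normalize $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For a K\"ahler form $\omega$ we write $\square_\omega=\tr_\omega dd^c$. Besides Yau's theorem \cite{Y}, we use the following uniform estimate. Its constant does not depend on the manifold.

\begin{thm}[{\cite[Theorem A]{GL}}]\label{GL}
Let $(W,\omega_0)$ be a compact K\"ahler manifold of dimension $n$, and $\mu$ a smooth probability volume form on $W$. Suppose that $\int(-\psi)^{n+1}d\mu\le M$ for all $\omega_0$-psh functions $\psi$ with $\sup\psi=0$. If $\omega_0+dd^cv$ is a K\"ahler form whose volume form is proportional to $\mu$, then $\osc v$ is bounded by a constant depending only on $n$ and $M$.
\end{thm}

\section{Approximation of big divisors}\label{sec3}

We write $\mathbf B_+$ for the augmented base locus.

\begin{lem}\label{uniform}
Let $D$ be a big Cartier divisor on a smooth variety $X$ of dimension $n$. There are an integer $a>0$, a resolution $\pi_0:W_0\to X$, and a divisor $G\ge0$ supported in $\mathbf B_+(\pi_0^*D)$ such that, for all $m>a$ and all $E$ over $X$,
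\begin{gather*}
\ord_E|aD|\le\ord_EG,\qquad \ord_E|mD|\le m\sigma_E(D)+\ord_EG,\\
\ord_E|K_X+mD|\ge m\sigma_E(D)-\ord_EG.
\end{gather*}
\end{lem}

\begin{proof}
Choose a very ample divisor $A$ such that $H=K_X+(n+1)A$ is very ample. Choose $a$ such that the base locus of $|aD-H|$ lies in $\mathbf B_+(D)$. Let $G$ be the fixed part of this system on a log resolution $W_0$. Its support lies in $\pi_0^{-1}\mathbf B_+(D)\subseteq\mathbf B_+(\pi_0^*D)$, by \cite[Proposition 2.3]{BBP}. The first inequality is clear.

For $k>0$, the sheaf $\mathcal J(\|kD\|)\otimes\mathcal O_X(kD+H)$ is globally generated, and subadditivity gives $\ord_E\mathcal J(\|kD\|)\le k\sigma_E(D)$; see \cite[\S11.2]{L}. Taking $k=m-a$ gives the second inequality.

Finally, $(m+a)D=(K_X+mD)+(aD-H)+(H-K_X)$, and $H-K_X$ is free. Hence $(m+a)\sigma_E(D)\le\ord_E|K_X+mD|+\ord_EG$.
\end{proof}

\begin{lem}\label{member}
Let $X$ be $\Q$-factorial and klt. Let $P$ be a pseudo-effective $\R$-divisor, $A$ an ample $\R$-divisor, and $\epsilon>0$. Then there is $0\le G\sim_\R P+A$ such that $\ord_EG\le\sigma_E(P)+\epsilon\,l_X(E)$ for all $E$ over $X$.
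\end{lem}

\begin{proof}
Let $S$ be a general member of a free linear system on a log resolution $W$ of $X$. The divisor $S-K_{W/X}$ has simple normal crossing support and coefficients at most $1$, so $\ord_ES\le l_X(E)$ for all $E$. Applying this to large multiples of ample Cartier divisors proves the case $P=0$.

In general, write $A=A'+A''$ with $A'$ and $A''$ ample and $P+A'$ a $\Q$-divisor. By Lemma \ref{uniform} on a resolution, Lemma \ref{compare}, and the remark above, a general $G_m\in|m(P+A')|$ satisfies
$$\ord_EG_m\le m\sigma_E(P+A')+C\,l_X(E)\le m\sigma_E(P)+C\,l_X(E)$$
for large and divisible $m$, with $C$ independent of $m$. Add to $\frac1mG_m$ the divisor given by the first case for $A''$.
\end{proof}

A Fujita approximation that also controls $K_{W/X}$ was conjectured by Li \cite{Li}. We include a proof and make no claim of priority for it.

\begin{lem}\label{fujita}
Let $D$ be a big $\Q$-divisor and $B$ an $\R$-divisor on a smooth variety $X$ of dimension $n$. There are resolutions $\pi_j:W_j\to X$ and decompositions $\pi_j^*D\sim_\Q P_j+F_j$, with $P_j$ ample and $F_j\ge0$, such that
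$$P_j^n\to\vol(D)\qquad\text{and}\qquad(F_j+K_{W_j/X})\cdot P_j^{n-1}\to0.$$
We may assume that $\Supp(F_j+K_{W_j/X})\cup\pi_j^{-1}\Supp B$ has simple normal crossings.
\end{lem}

\begin{proof}
It suffices to obtain the two limits with $P_j$ nef and big. Indeed, both intersection numbers are unchanged on a higher model. On a suitable such model, Kodaira's lemma gives an arbitrarily small perturbation with the remaining properties.

We may assume that $D$ is Cartier. Take $a$, $W_0$ and $G$ from Lemma \ref{uniform}, and put $m=j!$ with $j$ large. Let $W_j\to W_0$ resolve $|mD|$, with moving part $mP_j$ and fixed part $mF_j$. Then $P_j^n\to\vol(D)$ by Fujita's theorem \cite[\S11.4]{L}. We use the same letter $G$ for its pull-backs.

The derivative of the volume at a big class, in the direction of a prime divisor contained in its augmented base locus, is zero \cite{BFJ}. Hence $\vol(\pi_0^*D+sG)=\vol(D)+o(s)$. On the other hand, the algebraic Morse inequality gives
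$$\vol(\pi_0^*D+sG)\ge\vol(P_j+sG)\ge P_j^n+ns\,G\cdot P_j^{n-1}-Cs^2$$
for $0\le s\le1$, with $C$ independent of $j$ \cite[\S3]{BFJ}. It follows that $G\cdot P_j^{n-1}\to0$. Since $aF_j\le G$, we also have $F_j\cdot P_j^{n-1}\to0$.

It remains to show that $\ord_EK_{W_j/X}\le(n+2)\ord_EG$ for every prime divisor $E\subset W_j$ with $E\cdot P_j^{n-1}>0$. Let $g:W_j\to Z$ be the Stein factorization of the morphism given by $|mP_j|$. It is birational and an isomorphism at the generic point of $E$. We have $mP_j\sim g^*H_Z$ with $H_Z$ ample and free. By Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity, $g_*\omega_{W_j}\otimes\mathcal O_Z((n+1)H_Z)$ is globally generated. So some $S\in|K_{W_j}+(n+1)mP_j|$ does not contain $E$.

The divisor $S+(n+1)mF_j-K_{W_j/X}$ is the pull-back of a member of $|K_X+(n+1)mD|$. Therefore
$$\ord_EK_{W_j/X}\le(n+1)\ord_E|mD|-\ord_E|K_X+(n+1)mD|.$$
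By Lemma \ref{uniform}, the right-hand side is at most $(n+2)\ord_EG$.
\end{proof}

\section{Divisorial Zariski decomposition of $K_\F+B$}\label{sec4}

We first work on a smooth variety. For an $\R$-divisor $B$ we write $B=B^+-B^-$, where $B^+$ and $B^-$ are effective and have no common component.

\begin{prop}\label{key}
Let $X$ be smooth of dimension $n$, and let $\F$ be a distribution on $X$. Let $B$ be an $\R$-divisor with simple normal crossing support and coefficients less than $1$, such that $K_X+B$ is nef. Let $A$ be an ample $\R$-divisor such that $D=K_\F+B^++2A$ is a big $\Q$-divisor. Then
\begin{itemize}
\item[(1)] $\vol(D)\ge A^n$, and
\item[(2)] $\sigma_E(D)\le\ord_EB^-+1-\iota(E)$ for every prime divisor $E$ on $X$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1. Data on $X$.} Let $q$ be the corank of $\F$. The determinant of $T_X\to T_X/\F$ is a section
$$\theta\in H^0\bigl(X,\Omega_X^q(K_\F-K_X)\bigr)$$
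with no zero in codimension one. Fix a smooth metric on $\mathcal O_X(K_\F-K_X)$, with curvature $\Theta$. It is used in all norms of $\theta$ below. Fix K\"ahler forms $\omega_X\in c_1(A)$ and $\eta\in c_1(K_X+B+A)$. Write $[B^-]=\beta+dd^cg$, with $\beta$ smooth and $g\le0$. Then
$$\alpha:=\Theta+\eta+\beta+\omega_X\in c_1(D).$$
By the $\partial\bar\partial$-lemma there is a probability measure $\mu$ on $X$ with
$$\Ric\mu=[B]+\omega_X-\eta.$$
Locally it is a smooth volume form times $\prod|z_i|^{-2b_i}$, where the $b_i<1$ are the coefficients of $B$. So its density is in $L^p$ for some $p>1$. By the uniform Skoda integrability theorem \cite{GZ}, there are $c_0,C>0$ such that
\begin{equation}\label{skoda}
\int_Xe^{-c_0\phi}\,\omega_X^n\le C,\qquad\text{and hence}\qquad\int_X(1-\phi)^{n+1}d\mu\le C,
\end{equation}
for all $\alpha$-psh functions $\phi$ with $\sup\phi=0$.

Apply Lemma \ref{fujita} to $D$ and $B$. We omit the index $j$ and write $\pi:W\to X$ and $\pi^*D\sim_\Q P+F$. We use the same letters for the pull-backs of forms, functions and measures. Constants $C$ are independent of $j$, while constants $C_W$ may depend on it. Neither depends on the parameter $\delta$ introduced below.

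\begin{cl}\label{reference}
There is a K\"ahler form $\omega_0\in c_1(P)$ such that $\int(-\psi)^{n+1}d\mu\le C$ for all $\omega_0$-psh functions $\psi$ with $\sup\psi=0$.
\end{cl}

\begin{proof}[Proof of Claim \ref{reference}]
Take a K\"ahler form $\omega_1\in c_1(P)$ and write $\omega_1+[F]=\alpha+dd^c\phi_1$. Let $V$ be the upper semicontinuous envelope of all $\omega_1$-psh functions $\psi$ with $\psi+\phi_1\le0$. Then $V$ is $\omega_1$-psh and $V+\phi_1\le0$. The function $V$ is a decreasing limit of smooth strictly $\omega_1$-psh functions \cite{GZ}. By compactness of $W$, one of them, say $\psi_0\ge V$, satisfies $\phi_0:=\psi_0+\phi_1\le1$. Put $\omega_0=\omega_1+dd^c\psi_0$.

Let $\psi$ be $\omega_0$-psh with $\sup\psi=0$, and put $c=\sup(\psi+\phi_0)$. Then $\psi+\psi_0-c\le V\le\psi_0$, so $c\ge0$. The function $\phi=\psi+\phi_0-c$ descends to an $\alpha$-psh function on $X$ with supremum $0$, and $-\psi\le1-\phi$. Now use \eqref{skoda}.
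\end{proof}

\emph{Step 2. The K\"ahler metrics.} Put $B_W=\pi^*B-K_{W/X}$. Its coefficients are less than $1$. Let $\sum E_i$ be the simple normal crossing divisor in Lemma \ref{fujita}. Let $s_i$ be the canonical section of $\mathcal O_W(E_i)$, and choose smooth metrics with $|s_i|\le1$. For $0<\delta<1$ and $G=\sum g_iE_i$, put
$$\gamma_G=\sum_i g_i\log\Bigl(1+\frac{\delta}{|s_i|^2}\Bigr),\qquad
\tau_G=[G]+dd^c\gamma_G,\qquad
\chi=\sum_i\frac{\delta}{|s_i|^2+\delta}.$$
Then $\tau_G$ is a smooth form in $c_1(G)$. The form $\tau_{E_i}$ is the sum of a semi-positive form and $\delta/(|s_i|^2+\delta)$ times the curvature of $\mathcal O_W(E_i)$. Hence $\tau_G\ge-C_W\chi\omega_0$ for each fixed $G\ge0$.

Let $\mu_\delta$ be the probability measure proportional to $e^{-\gamma_{B_W}}\mu$. It is a smooth volume form on $W$. As $\delta\to0$, it converges to $\mu$ in $L^p(W)$ for some $p>1$ depending on $W$. By Yau's theorem there is a K\"ahler form $\omega\in c_1(P)$ with $\omega^n=(P^n)\mu_\delta$. It satisfies
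\begin{equation}\label{ricci}
\Ric\omega=\tau_{B_W}+\omega_X-\eta.
\end{equation}
Write $\omega+[F]=\alpha+dd^c\varphi$ with $\sup\varphi=0$. The function $\varphi$ descends to an $\alpha$-psh function on $X$.

By H\"older's inequality on $W$, Claim \ref{reference} also holds for $\mu_\delta$, with $C+1$ in place of $C$, once $\delta$ is small. So Theorem \ref{GL} gives the following.
\begin{itemize}
\item[($*$)] If $\omega'=\omega_0+dd^cv$ is a K\"ahler form with $\omega'^n\le3^n\omega^n$, then $\osc v\le C$.
\end{itemize}
In particular, the potential of $\omega$ is bounded independently of $\delta$. The Chern--Levine--Nirenberg inequality then gives $\int(-\log|s_i|^2)\,\omega_0\wedge\omega^{n-1}\le C_W$. Thus the set $\{|s_i|^2\le\sqrt\delta\}$ has mass at most $C_W/|\log\delta|$ for $\omega_0\wedge\omega^{n-1}$. Outside this set, the $i$-th term of $\chi$ is at most $\sqrt\delta$. Therefore
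\begin{equation}\label{chi}
\int_W\chi\,\omega_0\wedge\omega^{n-1}\to0\qquad(\delta\to0).
\end{equation}

\emph{Step 3. The Bochner inequality.} For $C_W$ large, the form
$$\rho=\eta+\tau_{\pi^*B^-+K_{W/X}}+C_W\chi\omega_0$$
is semi-positive, and $\Ric\omega\ge-\rho$ by \eqref{ricci}. We may also assume that
$$e:=\tr_\omega\bigl(\tau_{F+K_{W/X}}+C_W\chi\omega_0\bigr)\ge0.$$
Each eigenvalue of the mean curvature of $\Omega_W^q$ is a sum of $q$ of the $n$ eigenvalues of $-\Ric\omega$, so it is at most $\tr_\omega\rho$. The Bochner formula therefore gives
$$\square_\omega\log|\theta|_\omega^2\ge-\tr_\omega(\rho+\Theta)$$
where $\theta\ne0$. Put $\gamma=\gamma_{\pi^*B^--F}$ and
$$u=\log|\theta|_\omega^2+g-\varphi+\gamma.$$
The function $g-\varphi+\gamma$ is smooth on $W$, and
$$dd^c(g-\varphi+\gamma)=\tau_{\pi^*B^-}-\tau_F-\omega+\Theta+\eta+\omega_X.$$
Consequently
\begin{equation}\label{bochner}
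\square_\omega u\ge-n+\tr_\omega\omega_X-e.
\end{equation}
Since $u$ is quasi-psh, this holds on all of $W$ as an inequality of measures.

Put $\bar e=\int e\,d\mu_\delta$. By \eqref{chi}, $\bar e$ tends to $n(F+K_{W/X})\cdot P^{n-1}/P^n$ as $\delta\to0$. We now choose $\delta=\delta_j$ so small that ($*$) holds and, as $j\to\infty$,
\begin{itemize}
\item[(a)] $\bar e\to0$;
\item[(b)] $\mu_\delta\to\mu$ in total variation, and $\gamma\to0$ in measure on $X$;
\item[(c)] on each compact subset of $X\setminus\Supp B$, eventually $\mu_\delta\ge\mu/2$.
\end{itemize}
Condition (c) can be arranged because $B_W^+$ lies over $\Supp B$.

Integrating \eqref{bochner}, we obtain
\begin{equation}\label{trace}
n\,\frac{\pi^*A\cdot P^{n-1}}{P^n}=\int\tr_\omega\omega_X\,d\mu_\delta\le n+\bar e.
\end{equation}
The Khovanskii--Teissier inequality gives $\pi^*A\cdot P^{n-1}\ge(A^n)^{1/n}(P^n)^{(n-1)/n}$. Letting $j\to\infty$ proves (1).

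\emph{Step 4. An upper bound.} Let $w$ be the sm</br>ooth function on $W$ with
$$\square_\omega w=e-\bar e,\qquad\int_X\arctan(w)\,\omega_X^n=0.$$

\begin{cl}\label{error}
As $j\to\infty$, $w\to0$ in measure on $X$.
\end{cl}

\begin{proof}[Proof of Claim \ref{error}]
Put $T=\arctan w$. Since $0<\arctan'\le1$ and $e\ge0$, integration by parts gives
$$\int|dT|_\omega^2\,d\mu_\delta\le C\int T\,(\bar e-e)\,d\mu_\delta\le C\bar e.$$
We have $|dT|_{\omega_X}\le(\tr_{\omega_X}\omega)^{1/2}|dT|_\omega$ and $\int\omega\wedge\omega_X^{n-1}\le D\cdot A^{n-1}$. By (a), (c) and the Cauchy--Schwarz inequality, $dT\to0$ in $L^1_{\rm loc}(X\setminus\Supp B)$. Here $dT$ is also the distributional derivative, because $T$ is bounded and is smooth outside a subvariety of $X$ of codimension at least two. The open set $X\setminus\Supp B$ is connected, and $T$ is uniformly bounded with mean zero. So the Poincar\'e inequality gives $T\to0$ in $L^1(X)$.
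\end{proof}

\begin{cl}\label{upper}
We have $u+w\le C$ on $W$ for all large $j$.
\end{cl}

\begin{proof}[Proof of Claim \ref{upper}]
Since $|\theta|_\omega^2\le C(\tr_\omega\omega_X)^q$, we have
$$u+w\le C+q\log\tr_\omega\omega_X-\varphi+\gamma+w.$$
By \eqref{trace}, \eqref{skoda}, (b) and Claim \ref{error}, there is a number $b$ such that the closed set $Z=\{u+w\ge b\}$ satisfies $\mu_\delta(Z)<3^{-n}$ for all large $j$. Choose a smooth function $f$ with $0<f\le3^n$, $f=3^n$ on $Z$, and $\int f\,d\mu_\delta=1$. Solve $(\omega+dd^c\psi)^n=f\omega^n$ by Yau's theorem. Applying ($*$) to $\omega$ and to $\omega+dd^c\psi$ gives $\osc\psi\le C$.

On $Z$, the inequality of arithmetic and geometric means gives $\square_\omega\psi\ge2n$. The function $u$ is smooth near $Z$, and \eqref{bochner} yields
$$\square_\omega(u+w+\psi)\ge n-\bar e>0\quad\text{on }Z.$$
Hence $u+w+\psi$ attains its maximum outside $Z$, and $u+w\le b+\osc\psi$.
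\end{proof}

\emph{Step 5. The multiplicity along $E$.} Put $\sigma=\sigma_E(D)$. Choose coordinates centered at a general point of $E$ and defined near the closed unit polydisc, such that $E=\{z_1=0\}$. Put
$$\omega_E=|z_1|^{-2}dd^c|z_1|^2+\sum_{k\ge2}dd^c|z_k|^2.$$
We have $\iota(E)=1$ exactly when $\theta\wedge dz_1$ does not vanish along $E$. So, if the chart is small enough,
\begin{equation}\label{lower}
\log|\theta|_{\omega_E}^2+g\ge\bigl(1-\iota(E)+\ord_EB^-\bigr)\log|z_1|^2-C.
\end{equation}
Since $\ord_EF\ge\sigma$, the function $\varphi-\sigma\log|z_1|^2+C|z|^2$ is psh. The maximum principle in the variable $z_1$ gives
\begin{equation}\label{phi}
\varphi\le\sigma\log|z_1|^2+C.
\end{equation}

For small $r>0$, consider the shells
\begin{align*}
S_r&=\{r<|z_1|<2r,\ |z_k|<1/2\text{ for }k\ge2\},\\
S_r'&=\{r/2<|z_1|<4r,\ |z_k|<1\text{ for }k\ge2\}.
\end{align*}
For the metric $\omega_E$, the pairs $S_r\subset S_r'$ are all isometric. The constants below are independent of $r$ as well as of $j$. By \eqref{skoda}, $\int_{S_r'}e^{-c_0\varphi}\omega_E^n\le Cr^{-2}$. Jensen's inequality then gives $\int_{S_r'}|\varphi|\,\omega_E^n\le C|\log r|$. Integrating $\omega\le\alpha+dd^c\varphi$ against a cut-off function, we find
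$$\int_{S_r}\tr_{\omega_E}\omega\;\omega_E^n\le C|\log r|.$$

Fix $r$, and then take $j$ large. By this estimate, (b) and Claim \ref{error}, there is a point of $S_r$ over which $\pi$ is an isomorphism and at which $\tr_{\omega_E}\omega\le C|\log r|$ and $|w|+|\gamma|\le1$. At this point we use $|\theta|^2_{\omega_E}\le C(\tr_{\omega_E}\omega)^q|\theta|^2_\omega$. Together with \eqref{lower}, \eqref{phi} and Claim \ref{upper}, it gives
$$\bigl(1-\iota(E)+\ord_EB^--\sigma\bigr)\log r^2\le C+q\log|\log r|.$$
Letting $r\to0$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\pi:W\to X$ be a log resolution of $(X,B)$ containing $E$. Write $K_W+B_W=\pi^*(K_X+B)$ and put $D=K_{\F_W}+B_W^+$. Let $H$ be ample on $W$ and $n=\dim X$.

By Proposition \ref{key} (1) and the continuity of the volume, we have $\vol(D+2sH)\ge s^nH^n$ whenever $s>0$ and $D+2sH$ is big. So the infimum of such $s$ is zero, and $D$ is pseudo-effective. Proposition \ref{key} (2) and lower semicontinuity now give
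$$\sigma_E(D)\le\ord_EB_W^-+1-\iota(E).$$

The divisor $R=(K_W-K_{\F_W})-\pi^*(K_X-K_\F)$ is exceptional, and so is $B_W^-$. Moreover
$$\pi^*(K_\F+B)+B_W^-+R^-=D+R^+.$$
By Lemma \ref{sigma}, $K_\F+B$ is pseudo-effective and
$$\sigma_E(K_\F+B)\le\ord_ER+1-\iota(E)=l_X(E)-l_\F(E).\qedhere$$
\end{proof}

\section{Log minimal model program with scaling}\label{sec5}

Iterating Theorem \ref{main3} turns a nef adjoint divisor of $\F$ into an ordinary log canonical divisor.

\begin{prop}\label{comparison}
Let $X$ be $\Q$-factorial and klt, and let $\F$ be a distribution on $X$. Let $0\le t<1$ and $\Gamma\ge0$. Suppose that
$$D=tK_\F+(1-t)K_X+\Gamma$$
is nef, and that for some $c>0$ and all $E$ over $X$ we have
\begin{equation}\label{margin}
t\,l_\F(E)+(1-t)l_X(E)-\ord_E\Gamma\ge c\,l_X(E).
\end{equation}
Then, for every ample $\R$-divisor $A$, there is $B\ge\Gamma$ such that $(X,B)$ is klt and $K_X+B\sim_\R\frac1{1-t}D+A$.
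\end{prop}

\begin{proof}
For $s\gg0$, the divisor $\frac1{1-t}D+sA-K_X$ is ample. So there is a klt pair $(X,B)$ with
\begin{equation}\label{iterate}
K_X+B\sim_\R\tfrac1{1-t}D+sA.
\end{equation}
Suppose that we have such a pair for some $s>0$. Then $K_X+B$ is nef. By Theorem \ref{main3} and Lemma \ref{member}, there is
$$0\le G\sim_\R t(K_\F+B)+\tfrac{1-t}2sA$$
with $\ord_EG\le t\bigl(l_X(E)-l_\F(E)\bigr)+\frac c2l_X(E)$ for all $E$. By \eqref{margin}, $l_X(E)-\ord_E(\Gamma+G)\ge\frac c2l_X(E)$. Thus $(X,\Gamma+G)$ is klt, and
$$K_X+\Gamma+G\sim_\R D+t(K_X+B)+\tfrac{1-t}2sA\sim_\R\tfrac1{1-t}D+\tfrac{1+t}2sA.$$
This is \eqref{iterate} with $s$ replaced by $\frac{1+t}2s$, and the new boundary contains $\Gamma$. After finitely many repetitions we have $s<1$. Finally, add a general effective divisor that is $\R$-linearly equivalent to $(1-s)A$.
\end{proof}

\begin{defi}[Log minimal model program with scaling]\label{scaling}
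Let $X$ be $\Q$-factorial and klt, and put $K=K_\F+\Delta$ with $\Delta\ge0$. Let $H=A+S$, where $A$ is ample, $S\ge0$, $(X,\F,\Delta+S)$ is lc, and $K+H$ is nef. Start with $X_0=X$, and denote transforms on $X_i$ by the index $i$. Put
$$\lambda_i=\inf\{\lambda\ge0\mid K_i+\lambda H_i\text{ is nef}\}.$$
If $\lambda_i=0$, the program stops. Otherwise we contract an extremal ray $R_i$ with $K_i\cdot R_i<0$ and $(K_i+\lambda_iH_i)\cdot R_i=0$. If the contraction is of fiber type, the program stops with a Mori fiber space. If not, $X_i\dashrightarrow X_{i+1}$ is the divisorial contraction or the flip.
\end{defi}

\begin{thm}\label{run}
In Definition \ref{scaling}, the rays, contractions and flips exist. Every $X_i$ is $\Q$-factorial and klt, and every $(X_i,\F_i,\Delta_i)$ is lc. If $\lambda>0$ and $\lambda_i\le\lambda\le\lambda_{i-1}$, where $\lambda_{-1}=1$, then $K_i+\lambda H_i$ is semi-ample. If the program is infinite, then $\lambda_i\to0$.
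\end{thm}

\begin{proof}
Fix $0<\epsilon<\frac12$ such that
$$A_\lambda:=\tfrac12A+\epsilon(K+\lambda S-K_X)$$
is ample for all $\lambda\in[0,1]$. Put $\lambda^-=\lambda-\epsilon\lambda^2/4$. Suppose that the program has reached a $\Q$-factorial klt variety $X_i$.

\begin{cl}\label{ordinary}
Let $\lambda>0$ with $\lambda_i\le\lambda\le\lambda_{i-1}$. There are $B,C\ge0$ on $X_i$ such that $B$ is big, $(X_i,B+C)$ is klt, and
$$K_{X_i}+B\sim_\R\frac{K_i+\lambda^-H_i}{\epsilon\lambda},\qquad
K_{X_i}+B+C\sim_\R\frac{K_i+\lambda H_i}{\epsilon\lambda}.$$
\end{cl}

\begin{proof}[Proof of Claim \ref{ordinary}]
Put $t=1-\epsilon\lambda$. By Lemma \ref{member}, there are effective divisors $A'\sim_\R\frac\lambda2A$ and $A''\sim_\R\lambda A_\lambda$ on $X$ with $\ord_E(A'+A'')\le\frac{1-t}2l_X(E)$ for all $E$. Put
$$\Gamma=t(\Delta+\lambda S)+A'+A'',\qquad D=tK_\F+(1-t)K_X+\Gamma.$$
Then $D\sim_\R K+\lambda H$. Since $(X,\F,\Delta+\lambda S)$ is lc, \eqref{margin} holds on $X$ with $c=\frac{1-t}2$.

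The divisor $D_i$ is nef, and each of the preceding steps is $D$-non-positive. By the negativity lemma, the pull-back of $D$ to a common resolution is at least the pull-back of $D_i$. So the left-hand side of \eqref{margin} does not decrease when we pass from $X$ to $X_i$. By Lemma \ref{compare}, \eqref{margin} holds on $X_i$ for some $c>0$.

Since $A_i''$ is big, we can write $A_i''\sim_\R M+G$ with $M,G\ge0$ and $M$ ample. In $\Gamma_i$, replace $A_i''$ by $(1-\delta)A_i''+\delta(M+G)$. For small $\delta>0$ this preserves \eqref{margin}, with a smaller $c$. Put $C=\frac\lambda4S_i+\frac12A_i'$. Then $C\sim_\R\frac\lambda4H_i$ and $\Gamma_i\ge2C+\delta M$.

Apply Proposition \ref{comparison} with the ample divisor $\delta M$. It gives a klt pair $(X_i,B')$ with $B'\ge\Gamma_i$ and $K_{X_i}+B'\sim_\R\frac1{\epsilon\lambda}D_i+\delta M$. The divisor $B=B'-\delta M-C$ satisfies $B\ge C$, so it is effective and big. It has the required properties.
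\end{proof}

The semi-ampleness follows from Claim \ref{ordinary} and Theorem \ref{bchm}. Suppose that $\lambda_i>0$, and apply the claim with $\lambda=\lambda_i$. Then the steps with $j\ge i$ and $\lambda_j>\lambda_i^-$ are exactly the steps of a $(K_{X_i}+B)$-minimal model program with scaling of $C$. By Theorem \ref{bchm}, they exist and are finite in number, and their outputs are $\Q$-factorial and klt. Each step is $K$-negative, so the negativity lemma shows that log canonicity is preserved.

Finally, suppose that the program is infinite and $\lambda_\infty=\lim\lambda_i>0$. Then $\lambda_i^-<\lambda_\infty$ for large $i$. This contradicts the finiteness just proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose $m>1$ such that $K+mA$ is nef, and run the program with $H=mA$. As long as $\lambda_i>1/m$, its steps are $(K+A)$-negative. By Theorem \ref{run}, we reach either a Mori fiber space or a first index $i$ with $\lambda_i\le1/m$. In the second case $K_i+A_i$ is semi-ample.
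\end{proof}

\section{Existence of minimal models in the case $\nu=0$}\label{sec6}

We can now argue as Druel \cite{D} and Gongyo \cite[Theorem 5.1]{G} do.

\begin{thm}\label{termination}
In Definition \ref{scaling}, suppose that $\nu(K_\F+\Delta)=0$. Then every program with scaling of $H$ terminates with a log minimal model $(Y,\F_Y,\Delta_Y)$, and $K_{\F_Y}+\Delta_Y\equiv0$.
\end{thm}

\begin{proof}
By Lemma \ref{sigma} (3), $K\equiv N:=\sum_{E\subset X}\sigma_E(K)E$. In particular, the program cannot end with a Mori fiber space. By lower semicontinuity, there is $\delta>0$ such that $\sigma_E(K+\lambda H)>0$ for every component $E$ of $N$ and all $0\le\lambda<\delta$. By Theorem \ref{run}, some $\lambda_i$ is less than $\delta$.

On a common resolution, the pull-back of $K+\lambda_iH$ is the sum of the pull-back of the nef divisor $K_i+\lambda_iH_i$ and an effective divisor that is exceptional over $X_i$. Hence $\sigma_E(K+\lambda_iH)=0$ for every prime divisor $E$ on $X_i$. So all components of $N$ have been contracted, and $K_i\equiv0$. The program therefore stops at $Y=X_i$. The required inequalities between discrepancies follow from the negativity lemma.
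\end{proof}

It remains to remove the assumption on the singularities of $X$. The next statement replaces the dlt blow-up. It does not require resolving the singularities of $\F$.

\begin{prop}\label{crepant}
Let $(X,\F,\Delta)$ be lc. There is a birational morphism $f:X'\to X$ such that $X'$ is $\Q$-factorial and klt, and $l_{\F,\Delta}(E)=0$ for every $f$-exceptional prime divisor $E$.
\end{prop}

\begin{proof}
Let $W\to X$ be a log resolution, with reduced exceptional divisor $\Sigma_W$. Choose a rational number $0<\delta<1$ smaller than every positive value of $l_{\F,\Delta}$ on the components of $\Sigma_W$. By \cite[Theorem 1.2]{BCHM}, the pair $(W,(1-\delta)\Sigma_W)$ has a $\Q$-factorial log terminal model $(X',(1-\delta)\Sigma)$ over $X$. Its log canonical divisor is semi-ample over $X$. Let $H$ be sufficiently ample on $X$, and take a general effective $H'\sim_\Q f^*H$. For $B=(1-\delta)\Sigma+H'$, the pair $(X',B)$ is klt and $K_{X'}+B$ is nef.

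Write $\F'=\F_{X'}$, $\Sigma=\sum E_k$, and $c_k=l_{\F,\Delta}(E_k)+1-\iota(E_k)$. Then $c_k\ge0$ and
$$(K_{\F'}+B)+f_*^{-1}\Delta+\delta\Sigma\sim_\R f^*(K_\F+\Delta+H)+\sum c_kE_k.$$
By Theorem \ref{main3}, the value of $\sigma_{E_k}$ on the left-hand side is at most $1-\iota(E_k)+\delta$. By Lemma \ref{sigma} (2), its value on the right-hand side is at least $c_k$. Hence $l_{\F,\Delta}(E_k)\le\delta$, and the choice of $\delta$ gives $l_{\F,\Delta}(E_k)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The second assertion follows from Theorems \ref{run} and \ref{termination}. For the first, take $f:X'\to X$ from Proposition \ref{crepant}, and put $\Delta'=f_*^{-1}\Delta+\sum\iota(E_k)E_k$. Then
$$K_{\F'}+\Delta'=f^*(K_\F+\Delta).$$
So $(X',\F',\Delta')$ is lc and $\nu(K_{\F'}+\Delta')=0$. Theorem \ref{termination} gives a log minimal model of $(X',\F',\Delta')$. It is also a log minimal model of $(X,\F,\Delta)$.
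\end{proof}

\begin{rem}
For $\nu(K_\F+\Delta)>0$ we obtain only $\lambda_i\to0$, so Conjecture \ref{conj} is not proved here in that range. We also do not prove the analogue for distributions of the abundance statement \cite[Theorem 1.2]{G}. Theorem \ref{main1} reduces it to the case where $X$ is $\Q$-factorial and klt and $K_\F+\Delta\equiv0$.
\end{rem}

\begin{thebibliography}{BCHM}

\bibitem[ACSS]{ACSS} F.~Ambro, P.~Cascini, V.~V.~Shokurov and C.~Spicer, \emph{Positivity of the moduli part}, arXiv:2111.00423.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BBP]{BBP} S.~Boucksom, A.~Broustet and G.~Pacienza, \emph{Uniruledness of stable base loci of adjoint linear systems via Mori theory}, Math. Z. \textbf{275} (2013).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

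\bibitem[Br]{Br} M.~Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem[CP]{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[C+]{C+} P.~Cascini, J.~Han, J.~Liu, F.~Meng, C.~Spicer, R.~Svaldi and L.~Xie, \emph{Minimal model program for algebraically integrable adjoint foliated structures}, arXiv:2408.14258.

\bibitem[CS1]{CS1} P.~Cascini and C.~Spicer, \emph{MMP for co-rank one foliations on threefolds}, Invent. Math. \textbf{225} (2021).

\bibitem[CS2]{CS2} P.~Cascini and C.~Spicer, \emph{On the MMP for rank one foliations on threefolds}, arXiv:2012.11433.

\bibitem[CHLX]{CHLX} G.~Chen, J.~Han, J.~Liu and L.~Xie, \emph{Minimal model program for algebraically integrable foliations and generalized pairs}, arXiv:2309.15823.

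\bibitem[D]{D} S.~Druel, \emph{Quelques remarques sur la d\'ecomposition de Zariski divisorielle sur les vari\'et\'es dont la premi\`ere classe de Chern est nulle}, Math. Z. \textbf{267} (2011).

\bibitem[E]{E} I.~Enoki, \emph{Stability and negativity for tangent sheaves of minimal K\"ahler spaces}, Lecture Notes in Math. 1339, Springer, 1988.

\bibitem[G]{G} Y.~Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero}, Math. Res. Lett. \textbf{18} (2011); arXiv:1101.1394.

\bibitem[GL]{GL} V.~Guedj and C.~H.~Lu, \emph{Quasi-plurisubharmonic envelopes 1: uniform estimates on K\"ahler manifolds}, arXiv:2106.04273.

\bibitem[GZ]{GZ} V.~Guedj and A.~Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Math. 26, 2017.

\bibitem[Gu]{Gu} H.~Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. \textbf{3} (2016).

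\bibitem[GPSS]{GPSS} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[L]{L} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li]{Li} C.~Li, \emph{K-stability and Fujita approximation}, arXiv:2102.09457.

\bibitem[LMX]{LMX} J.~Liu, F.~Meng and L.~Xie, \emph{Minimal model program for algebraically integrable foliations on klt varieties}, arXiv:2404.01559.

\bibitem[MZ]{MZ} S.~Matsumura and G.~Zhong, \emph{Positivity of compact K\"ahler varieties admitting an int-amplified endomorphism}, arXiv:2609.09869.

\bibitem[M1]{M1} M.~McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem[M2]{M2} M.~McQuillan, \emph{Semi-stable reduction of foliations}, IH\'ES preprint, 2005.

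\bibitem[N]{N} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[O1]{O1} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem[SS1]{SS1} C.~Spicer and R.~Svaldi, \emph{Local and global applications of the minimal model program for co-rank 1 foliations on threefolds}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[SS2]{SS2} C.~Spicer and R.~Svaldi, \emph{Effective generation for foliated surfaces: results and applications}, J. Reine Angew. Math. \textbf{795} (2023).

\bibitem[Y]{Y} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

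\end{document}
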